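\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}

\begin{document}

\title[Non-vanishing of quadratic twists]{Non-vanishing and large central values of quadratic twists of modular $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic or Maass newform with trivial character, having a quadratic twist of root number $+1$. We show unconditionally that $L(\frac12,f\otimes\chi_d)\neq0$ for $\gg X/(\log X)^{0.172}$ fundamental discriminants $|d|\leqs X$. This sharpens the bound $X/\log X$ of Ono and Skinner for holomorphic forms.
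\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a newform, holomorphic or Maass, of any level and with trivial character. Our subject is the counting function
$$
N_f(X)=\#\{|d|\leqs X:\ L(\tfrac12,f\otimes\chi_d)\neq0\},
$$
in which $d$ runs over fundamental discriminants. We assume throughout that some quadratic twist of $f$ has root number $+1$. This is automatic for holomorphic $f$, and without it $N_f(X)=0$.

A conjecture going back to Goldfeld \cite{Go} predicts that $N_f(X)\gg X$. Such a bound is known for certain forms satisfying congruences (see \cite{Ko,KL}). For elliptic curves it was proved by Heath-Brown \cite{HB} on the Riemann Hypothesis for the twists, and an unconditional proof of Goldfeld's conjecture is given in the recent preprint \cite{OA}. For general $f$ much less is known. Friedberg and Hoffstein \cite{FH} showed that $N_f(X)\to\infty$, and the method of Perelli and Pomyka{\l}a \cite{PP} gives $N_f(X)\gg X^{1-\varepsilon}$. For holomorphic $f$, Ono and Skinner \cite{OS} proved that $N_f(X)\gg X/\log X$. Under a hypothesis on $f$ modulo $2$, Ono \cite{On} replaced $\log X$ by $(\log X)^{1-\alpha}$ for some $\alpha=\alpha(f)>0$. Li's asymptotic formula for the second moment \cite{Li} also leads, by Cauchy's inequality, to $X/\log X$.

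We do not reach a positive proportion, but we lower the exponent of the logarithm to $3-2\sqrt2=0.1715\ldots$ for every $f$.

\begin{theorem}\label{thm1}
For every $\varepsilon>0$ and all large $X$,
$$
N_f(X)\gg_{f,\varepsilon}\frac{X}{(\log X)^{3-2\sqrt2+\varepsilon}}.
$$
\end{theorem}

By Kato's theorem \cite{Ka}, the same lower bound holds for the number of rank zero quadratic twists of any simple quotient of $J_0(q)$. Theorem \ref{thm1} is the case $\kappa=2-\sqrt2$ of a result on large deviations.

\begin{theorem}\label{thm2}
Let $2-\sqrt2\leqs\kappa\leqs2+\sqrt2$ and $\varepsilon>0$. For all large $X$,
$$
\#\big\{|d|\leqs X:\ L(\tfrac12,f\otimes\chi_d)\geqs(\log X)^{\kappa-\frac12-\varepsilon}\big\}\gg_{f,\varepsilon}\frac{X}{(\log X)^{\kappa^2/2+\varepsilon}}.
$$
\end{theorem}

The exponent $\kappa^2/2$ is the one predicted by the model of Keating and Snaith \cite{KS}. For elliptic curves and $\kappa\leqs1$, the moment bounds of Radziwi{\l\l} and Soundararajan \cite{RS} show that it is optimal.

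The proof compares a first and a second moment, weighted so as to select the $d$ whose partial Euler products have a prescribed size. Arguin and Bailey \cite{AB} argue in this way for $\zeta(s)$. We replace functions of sums over blocks of primes by short Dirichlet polynomials, as in \cite{RS} and Heap, Radziwi{\l\l} and Soundararajan \cite{HRS}. These methods need a twisted moment, and Li's evaluation of the second moment leaves no room for a long twist. Soundararajan and Young \cite{SY} and Li \cite{Li} treat the longest terms of the approximate functional equation separately. We cut it into many pieces, and attach to each piece only as much of the weight as its length allows.

\section{Plan of the proof of Theorem \ref{thm2}}

We replace $f$ by the newform of a twist $f\otimes\chi_{d_0}$ with root number $+1$, and write $q$ for its level and $\lambda(n)$ for its normalized (real) Hecke eigenvalues. Put $Q=(4qd_0)^2$, and let $\D$ be the set of squarefree $d\equiv1\bmod Q$ in $[X,2X]$. For $d\in\D$ the number $d_0d$ is a fundamental discriminant. Moreover $f\otimes\chi_d$ has conductor $qd^2$, root number $+1$, and the same local factors as $f$ at infinity and at the primes dividing $Q$.

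From now on the primes $p$ and the positive integers $n,n_1,n_2,\ell$ are always coprime to $Q$. For any integer $m$ put $\chi_m(n)=(\frac mn)$ and
$$
L(s,m)=\sum_n\frac{\lambda(n)\chi_m(n)}{n^s}=\prod_pL_p(s,m).
$$
For $d\in\D$ the number $L(d):=L(\frac12,d)$ is a fixed positive multiple of $L(\frac12,f\otimes\chi_d)$. Write $a_p=\lambda(p)/\sqrt p$. The Kim--Sarnak bound \cite{Ki} and Rankin--Selberg theory give
\begin{equation}\label{lambda}
|\lambda(p^j)|\leqs(j+1)p^{7j/64},\qquad\sum_{p\leqs x}a_p^2=\log\log x+O(1),\qquad\sum_{p\leqs x}a_p^2\log p\ll\log x.
\end{equation}

Fix a large integer $J$. Implied constants may depend on $f$ and $J$, and $A$ denotes an arbitrarily large constant. Set
$$
V=\frac{\log\log X}{J},\qquad U_j=e^{jV}\quad(0\leqs j\leqs J),\qquad y_0=1,\qquad y_j=\exp(U_j)\quad(j\geqs1).
$$
For $1\leqs j<J$ and $0\leqs i<J$ define
$$
P_j(m)=\sum_{y_{j-1}<p\leqs y_j}a_p\chi_m(p),\qquad
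W_i(m)=\exp\Big(-V^{-2/3}\sum_{1\leqs j\leqs i}\big(P_j(m)-\kappa V\big)^2\Big),
$$
and let $W=W_{J-1}$. By \eqref{lambda}, the sum of $a_p^2$ over each block is $V+O(1)$.

Let $\eta$ be a smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $1\leqs i<J$ put
$$
F_i(m)=\sum_n\frac{\lambda(n)\chi_m(n)}{\sqrt n}h_i(\log n),\qquad
h_i(v)=\eta\Big(\frac{\log X-v}{U_i}\Big)-\eta\Big(\frac{\log X-v}{U_{i+1}}\Big),
$$
and define $F_0(d)$ by
\begin{equation}\label{pieces}
\tfrac12L(d)=F_0(d)+F_1(d)+\dots+F_{J-1}(d).
\end{equation}

To explain these definitions, think of $L(d)$ as $\exp\sum_j(P_j(d)-V/2)$, where the $P_j$ are independent Gaussians of variance $V$. The weight $W$ then selects a set of density about $(\log X)^{-\kappa^2/2}$ on which $L(d)$ is about $(\log X)^{\kappa-1/2}$. The piece $F_i$ is shorter than $X$ by a factor $y_i$, which leaves room for $W_{i-1}$. Each block of primes in $W_{i-1}$ multiplies the weighted mean square of $F_i$ by $e^{\beta V}$, where
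$$
\beta=2\kappa-1-\kappa^2/2.
$$
Our hypothesis on $\kappa$ says exactly that $\beta\geqs0$. The pieces that carry little of the weight are therefore harmless.

The theorem rests on the following three propositions, which are proved in the remaining sections. Let $\Psi\not\equiv0$ be a smooth function supported in $[1,2]$ with $0\leqs\Psi\leqs1$.

\begin{proposition}\label{prop1}
We have
$$
\sum_{d\in\D}W(d)\ll X(\log X)^{-\kappa^2/2+6/J}.
$$
\end{proposition}

\begin{proposition}\label{prop2}
There is a constant $c>0$ such that, for large $X$,
$$
\sum_{d\in\D}\Psi(d/X)W(d)L(d)\geqs cX(\log X)^{-(1-\kappa)^2/2-1/J}.
$$
\end{proposition}

\begin{proposition}\label{prop3}
We have $\sum_{d\in\D}F_0(d)^2\ll Xe^{2V}$, and for $1\leqs i<J$,
$$
\sum_{d\in\D}W_{i-1}(d)F_i(d)^2\ll X\exp\big(\beta(i-1)V+5V\big).
$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm2}]
Since $W\leqs W_{i-1}\leqs1$ and $\beta\geqs0$, Proposition \ref{prop3} and \eqref{pieces} give
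$$
\sum_{d\in\D}W(d)L(d)^2\ll X(\log X)^{\beta+5/J}.
$$
Let $\mathcal G$ be the set of $d\in\D$ with $L(d)\geqs(\log X)^{\kappa-1/2-8/J}$. By Proposition \ref{prop1}, the other $d$ contribute at most $O(X(\log X)^{-(1-\kappa)^2/2-2/J})$ to the sum in Proposition \ref{prop2}. Cauchy's inequality now yields
$$
X^2(\log X)^{-(1-\kappa)^2-2/J}\ll\Big(\sum_{d\in\mathcal G}W(d)L(d)\Big)^2\ll|\mathcal G|\,X(\log X)^{\beta+5/J}.
$$
As $(1-\kappa)^2+\beta=\kappa^2/2$, we obtain $|\mathcal G|\gg X(\log X)^{-\kappa^2/2-7/J}$. It remains to take $J>8/\varepsilon$ and to rescale $X$.
\end{proof}

\section{Proof of Proposition \ref{prop1}}

Let $\X(p)$ be independent random variables, equal to $0$ with probability $1/p$ and otherwise equally likely to be $1$ or $-1$. Define $\Y(p)$ in the same way, with $1/(p+1)$ in place of $1/p$. We extend both completely multiplicatively, and write $P_j(\X)$, $W_i(\X)$, and so on, for the result of replacing $\chi_m$ by $\X$.

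\begin{lemma}\label{poly}
Let $r=2\lceil V^5\rceil$ and $0\leqs i<J$. There are real polynomials $T_i,R_i$ in $P_1,\dots,P_i$ with $|W_i-T_i|\leqs R_i$ identically, and
$$
\|R_i(\X)\|_2+\|R_i(\Y)\|_2\ll e^{-V^2/5}.
$$
Each of $T_i(m)$ and $R_i(m)$ has the form $\sum_\ell c(\ell)\chi_m(\ell)$, where $\ell\leqs y_i^r$ has no prime factor above $y_i$, and $\sum_\ell|c(\ell)|\leqs y_i^{3r}$.
\end{lemma}

\begin{proof}
Take $T_0=1$ and $R_0=0$. For $i\geqs1$, let $x\in\mathbb R^i$ have coordinates $V^{-1/3}(P_j-\kappa V)$. Then $W_i=\int\cos(\xi\cdot x)\,d\nu(\xi)$, where $\nu$ is the probability measure proportional to $e^{-|\xi|^2/4}d\xi$. Define $T_i$ by restricting this integral to $|\xi|\leqs V$ and keeping the terms of degree less than $r$ in the Taylor series of the cosine. We may then take
$$
R_i=\nu(|\xi|>V)+V^r|x|^r/r!.
$$
By Khintchine's inequality the $L^{2r}$ norm of $|x|$ is $O(V\sqrt r)$ in either model. So the second term has $L^2$ norm at most $(O(V^2/\sqrt r))^r\leqs e^{-r}$. The bounds on $\ell$ and $c(\ell)$ follow on multiplying out.
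\end{proof}

Note that $e^{-V^2/5}$ is smaller than any fixed negative power of $\log X$, and that $y_{J-1}^r=X^{o(1)}$.

Define $G_k(n)$ by $\sum_{a\bmod n}(\frac an)e(ak/n)=\epsilon_nG_k(n)$, where $\epsilon_n$ is $1$ or $\sqrt{-1}$ according as $n\equiv1$ or $3\bmod4$. We write $k\neq0$ as $k_1k_2^2$ with $k_1$ squarefree. By \cite[Lemma 2.3]{So}, the function $G_k(n)$ is multiplicative in $n$, we have $G_0(n)=n\,\E\X(n)$, and for $j\geqs1$:
\begin{itemize}
\item[(G1)] if $p\nmid k$, then $G_k(p)=\chi_k(p)\sqrt p$, and $G_k(p^j)=0$ for $j\neq1$;
\item[(G2)] if $p\,\|\,k$, then $G_k(p^2)=-p$, and $G_k(p^j)=0$ for $j\neq2$;
\item[(G3)] if $p^b\,\|\,k_2$ with $b\geqs0$, then $|G_k(p^j)|\leqs p^{j/2+\min(j/2,b)}$.
\end{itemize}
Fix an even Schwartz function $\Phi\geqs0$ with $\Phi\geqs1$ on $[-1,1]$ and $\widehat\Phi$ supported in $[-1,1]$. Poisson summation gives
\begin{equation}\label{poisson}
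\sum_{m\in\mathbb Z}\Phi\Big(\frac mM\Big)\chi_m(n)=M\widehat\Phi(0)\,\E\X(n)+\frac Mn\sum_{k\neq0}G_k(n)\widehat\Phi\Big(\frac{kM}n\Big),
\end{equation}
both sides being zero when $n\equiv3\bmod4$. The sum over $k$ vanishes if $n\leqs M$.

\begin{proof}[Proof of Proposition \ref{prop1}]
By Lemma \ref{poly} and \eqref{poisson},
$$
\sum_{d\in\D}W(d)\leqs\sum_m\Phi\Big(\frac m{2X}\Big)(T_{J-1}+R_{J-1})(m)\ll X\big(\E W(\X)+e^{-V^2/5}\big).
$$
Completing the square shows that, for bounded real $\alpha$,
\begin{equation}\label{tilt}
W_i\leqs\exp\big(\alpha(P_1+\dots+P_i-i\kappa V)+O(V^{2/3})\big).
\end{equation}
We take $\alpha=\kappa$ and use $\E e^{\kappa a_p\X(p)}\leqs e^{\kappa^2a_p^2/2}$, obtaining
$$
\E W(\X)\leqs\exp\big(-\kappa^2(J-1)V/2+O(V^{2/3})\big).
$$
This suffices, because $\kappa^2/2<6$.
\end{proof}

\section{Twisted second moments}

Fix a smooth real function $g$ supported in $[-1,1]$ with $\int g^2=1$. For real $u$ and $\tau$ put $\langle\tau\rangle=1+|\tau|$ and
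$$
S_m(u,\tau)=\sum_n\frac{\lambda(n)\chi_m(n)}{n^{1/2+i\tau}}\,g(\log n-u).
$$
This vanishes for $u\leqs-1$. A sum marked $\flat$ runs over squarefree integers of either sign.

\begin{proposition}\label{prop4}
There is a constant $B$ such that, uniformly in $K\geqs1$, $u$ and $\tau$,
$$
\sideset{}{^\flat}\sum_{|k|\leqs K}|S_k(u,\tau)|^2\ll K\langle\tau\rangle^B.
$$
\end{proposition}

For holomorphic forms of level one this is essentially the key estimate of Li \cite{Li}. We need all levels and Maass forms, as well as a twisted version, so we include a proof. The method is Li's, in particular the passage from $k$ to $kp^2$.

We begin by expressing general smooth sums through the $S_m$. Let $h$ be smooth, with all derivatives $O(e^{-v})$ as $v\to+\infty$. Writing $h(v)=\int h(v)g(v-u)^2du$ and applying Fourier inversion to $h(v)g(v-u)$, we get
\begin{equation}\label{decomp}
\sum_n\frac{\lambda(n)\chi_m(n)}{n^{1/2+i\tau_0}}h(\log n)=\iint c_h(u,\tau)S_m(u,\tau_0+\tau)\,du\,d\tau,
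\end{equation}
where
$$
c_h(u,\tau)=\frac1{2\pi}\int h(v)g(v-u)e^{i\tau v}dv\ll_A\langle\tau\rangle^{-A}\max_{j\leqs A}\ \sup_{|v-u|\leqs1}|h^{(j)}(v)|.
$$
The same applies to functions of two variables. We write $\tilde h(z)=\int h(v)e^{zv}dv$.

Next, with Euler factors at the primes dividing $Q$ omitted, let
$$
\mathcal Z(s_1,s_2)=\zeta(s_1+s_2)L(s_1+s_2,\sym^2f)L(2s_1,\sym^2f)L(2s_2,\sym^2f).
$$
The function $L(s,\sym^2f)$ is entire and polynomially bounded in vertical strips \cite{GJ}. Both $1/\zeta(s)$ and $1/L(s,\sym^2f)$ are holomorphic on $\re s\geqs1$, and they and their derivatives grow at most polynomially there (see \cite{Br,GL}). If $\re s_j\geqs9/20$ and $x_j=p^{-s_j}$, then $p^{7/64}|x_j|\leqs p^{-0.34}$. In this region the Euler factor of $\mathcal Z$ is therefore
\begin{equation}\label{Zp}
1+\sigma_p+O(p^{-1.02}),\qquad\text{where}\quad\sigma_p=\lambda(p)^2x_1x_2+\lambda(p^2)(x_1^2+x_2^2).
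\end{equation}

\begin{lemma}\label{euler}
For $k=k_1k_2^2\neq0$ and $\re s_1,\re s_2$ large,
$$
\sum_{n_1,n_2}\frac{\lambda(n_1)\lambda(n_2)}{n_1^{s_1}n_2^{s_2}}\frac{G_k(\ell n_1n_2)}{\sqrt{\ell n_1n_2}}=L(s_1,k_1)L(s_2,k_1)\frac{H(s_1,s_2)}{\mathcal Z(s_1,s_2)},
$$
where $H$ is holomorphic and $O((k_2\ell)^{2/3})$ for $\re s_1,\re s_2\geqs9/20$.
\end{lemma}

\begin{proof}
If $p\nmid k\ell$, then by (G1) the Euler factor on the left is $1+\chi_k(p)\lambda(p)(x_1+x_2)$. On multiplying it by $\prod_{j=1,2}(1-\chi_k(p)\lambda(p)x_j+x_j^2)$ we get $1-\sigma_p+O(p^{-1.02})$. If $p\mid k_1$ and $p\nmid k_2\ell$, then by (G2) the factor is $1-\sigma_p$, while $L_p(s,k_1)=1$. In both cases \eqref{Zp} shows that the Euler factor of $H$ is $1+O(p^{-1.02})$.

For the remaining primes let $p^b\,\|\,k_2$ and $p^c\,\|\,\ell$. Since $\min((c+j)/2,b)\leqs(b+c)/2+j/4$, it follows from (G3) that the Euler factor of $H$ is
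$$
\ll p^{(b+c)/2}\sum_{j\geqs0}\binom{j+3}3p^{-0.34j+j/4}\ll p^{(b+c)/2}.
$$
Taking the product gives the lemma.
\end{proof}

Let $B\geqs2$, and let $\LL(K_0)\geqs0$ be the least number such that
$$
\sideset{}{^\flat}\sum_{|k|\leqs K}|S_k(u,\tau)|^2\leqs\LL(K_0)K\langle\tau\rangle^B\qquad\text{for all }0<K\leqs K_0\text{ and all }u,\tau.
$$
This is finite. Indeed $L(s,k)$ is entire and
\begin{equation}\label{mellin}
S_k(u,\tau)=\frac1{2\pi i}\int_{(0)}L(\tfrac12+i\tau+z,k)\tilde g(z)e^{uz}dz,
\end{equation}
so that $S_k(u,\tau)\ll_k\langle\tau\rangle$ by the convexity bound.

\begin{lemma}\label{offdiag}
There is a constant $C\geqs0$, independent of $B$, with the following properties. First, $\E|S_\X(u,\tau)|^2\ll\langle\tau\rangle^C$. Second, with $N=e^{(u_1+u_2)/2}$, $K=8\ell N^2/M$ and $\Theta=\max(\langle\tau_1\rangle,\langle\tau_2\rangle)$,
\begin{multline*}
\sum_m\Phi\Big(\frac mM\Big)\chi_m(\ell)S_m(u_1,\tau_1)S_m(u_2,\tau_2)\\
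=M\widehat\Phi(0)\,\E\big[\X(\ell)S_\X(u_1,\tau_1)S_\X(u_2,\tau_2)\big]+O_B\big(\LL(K)\ell^2N\Theta^{B+C}\big).
\end{multline*}
\end{lemma}

\begin{proof}
The series $\sum\lambda(n_1)\lambda(n_2)\E\X(n_1n_2)n_1^{-s_1}n_2^{-s_2}$ has Euler factors $1+\sigma_p+O(p^{-1.02})$. It therefore equals $\mathcal ZH_0$, with $H_0$ holomorphic and bounded for $\re s_j\geqs9/20$. Hence
$$
\E|S_\X(u,\tau)|^2=\frac1{(2\pi i)^2}\iint(\mathcal ZH_0)(\tfrac12+i\tau+z_1,\tfrac12-i\tau+z_2)\tilde g(z_1)\tilde g(z_2)e^{u(z_1+z_2)}dz_1dz_2,
$$
on the lines $\re z_j=1/40$. We may assume $u\geqs-1$. Move $z_1$ to $\re z_1=-1/20$, crossing a simple pole at $z_1=-z_2$. The residue and the new integral are both bounded by a power of $\langle\tau\rangle$, which proves the first claim.

For the second we use \eqref{poisson} with $n=\ell n_1n_2$. The terms $k\neq0$ contribute $M(\sqrt\ell N)^{-1}\sum_{0<|k|\leqs K}I_k$, where
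$$
I_k=\sum_{n_1,n_2}\frac{\lambda(n_1)\lambda(n_2)}{n_1^{1/2+i\tau_1}n_2^{1/2+i\tau_2}}\frac{G_k(\ell n_1n_2)}{\sqrt{\ell n_1n_2}}\,w_k(\log n_1-u_1,\log n_2-u_2)
$$
and
$$
w_k(v_1,v_2)=g(v_1)g(v_2)e^{-(v_1+v_2)/2}\,\widehat\Phi\big(8kK^{-1}e^{-v_1-v_2}\big).
$$
The derivatives of $w_k$ are bounded uniformly in $k$. By Mellin inversion and Lemma \ref{euler},
$$
I_k=\sum_{n_1,n_2}\frac{\lambda(n_1)\lambda(n_2)\chi_{k_1}(n_1n_2)}{n_1^{1/2+i\tau_1}n_2^{1/2+i\tau_2}}\,h(\log n_1,\log n_2),
$$
where
$$
h(v_1,v_2)=\frac1{(2\pi i)^2}\iint\frac H{\mathcal Z}(\tfrac12+i\tau_1+z_1,\tfrac12+i\tau_2+z_2)\,\tilde w_k(z_1,z_2)\prod_{j=1,2}e^{z_j(u_j-v_j)}dz_j.
$$
Moving the contours to the right shows that $h$ vanishes unless $v_j\leqs u_j+1$. Now move them to $\re z_j=0$ and integrate by parts twice in each variable, using Cauchy's formula for the derivatives of $H$. This shows that each partial derivative of $h$ is
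$$
\ll(k_2\ell)^{2/3}\Theta^C\langle v_1-u_1\rangle^{-2}\langle v_2-u_2\rangle^{-2}.
$$
Here $C$ comes only from the growth of $1/\mathcal Z$ and its derivatives of order at most four. By \eqref{decomp},
$$
I_k\ll_A(k_2\ell)^{2/3}\Theta^C\prod_{j=1,2}\iint\frac{|S_{k_1}(u,\tau_j+\tau)|}{\langle u-u_j\rangle^2\langle\tau\rangle^A}\,du\,d\tau.
$$
We sum over squarefree $|k_1|\leqs K/k_2^2$ using the inequalities of Cauchy and Minkowski, and then over $k_2$, the sum $\sum k_2^{-4/3}$ being convergent. This gives $\sum_k|I_k|\ll\LL(K)K\ell^{2/3}\Theta^{B+C}$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop4}]
Take $B=9C+18$. Fix $K_0$ and write $\LL=\LL(K_0)$. No implied constant below depends on $K_0$. For $1\leqs K\leqs K_0$ let
$$
\Sigma(K,u,\tau)=\sideset{}{^\flat}\sum_{K/2<|k|\leqs K}|S_k(u,\tau)|^2,
$$
and let $\Delta$ be a large parameter.

Suppose first that $e^u\leqs K\sqrt\Delta$. Removing the Euler factor at $p$ gives
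$$
S_{kp^2}(u,\tau)=S_k(u,\tau)-\frac{\lambda(p)\chi_k(p)}{p^{1/2+i\tau}}S_k(u-\log p,\tau)+\frac{\chi_k(p)^2}{p^{1+2i\tau}}S_k(u-2\log p,\tau).
$$
We average over $\Delta\leqs p\leqs2\Delta$. The integers $kp^2$ are distinct, so
$$
\Sigma(K,u,\tau)\ll\frac{\log\Delta}\Delta\sum_m\Phi\Big(\frac m{8K\Delta^2}\Big)|S_m(u,\tau)|^2+\Delta^{-1/2}\LL K\langle\tau\rangle^B.
$$
Apply Lemma \ref{offdiag} with $\ell=1$, noting that the dual sum has length $e^{2u}/(K\Delta^2)\leqs K_0$. We find that
\begin{equation}\label{short}
\Sigma(K,u,\tau)\ll K\langle\tau\rangle^C\big(\Delta^2+\LL\langle\tau\rangle^B\Delta^{-1/4}\big)\qquad(e^u\leqs K\sqrt\Delta).
\end{equation}

Now suppose that $e^u>K$. For squarefree $k$ the functional equation reads
$$
L(\tfrac12+s,k)=|k|^{-2s}\gamma_k(s)L(\tfrac12-s,k).
$$
Here $\gamma_k$ accounts for the sign and for the places dividing $Q\infty$, and belongs to a finite set of functions. It is holomorphic for $\re s\leqs1/4$, polynomially bounded in vertical strips, and $O(1+|s|)$ for $|\re s|\leqs1/4$. Moving the contour in \eqref{mellin} to the left, we get
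$$
S_k(u,\tau)=|k|^{-2i\tau}\sum_n\frac{\lambda(n)\chi_k(n)}{n^{1/2-i\tau}}h(\log n),
$$
where
$$
h(v)=\frac1{2\pi i}\int_{(-1)}\gamma_k(i\tau+z)\tilde g(z)e^{z(v+u-2\log|k|)}dz.
$$
Put $u^*=2\log K-u<\log K$. Using the lines $\re z=\pm1/4$, we see that $h^{(j)}(v)\ll_j\langle\tau\rangle e^{-|v-u^*|/4}$. By \eqref{decomp} and Minkowski's inequality,
$$
\Sigma(K,u,\tau)^{1/2}\ll_A\langle\tau\rangle\iint e^{-|v-u^*|/4}\langle t\rangle^{-A}\,\Sigma(K,v,t-\tau)^{1/2}\,dv\,dt.
$$
Where $e^v\leqs K\sqrt\Delta$ we use \eqref{short}. On the remaining range $e^{-|v-u^*|/4}$ has integral $O(\Delta^{-1/8})$, and there we use the definition of $\LL$. Thus for every $u$,
$$
\Sigma(K,u,\tau)\ll K\langle\tau\rangle^{C+2}\big(\Delta^2+\LL\langle\tau\rangle^B\Delta^{-1/4}\big).
$$
Choose $\Delta=\Delta_0\langle\tau\rangle^{4C+8}$ and sum over dyadic ranges of $k$. This gives $\LL\ll\Delta_0^2+\LL\Delta_0^{-1/4}$. Since $\LL$ is finite, taking $\Delta_0$ to be a large constant shows that $\LL\ll1$.
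\end{proof}

\section{Proof of Proposition \ref{prop2}}

Let $\Gamma_Q(s)$ be $q^{s/2}$ times the product of the local factors of $L(\frac12+s,f)$ at the places dividing $Q\infty$. For $m\geqs1$ put
$$
\mathcal A(m)=2\sum_n\frac{\lambda(n)\chi_m(n)}{\sqrt n}\,\omega\Big(\frac nm\Big),\qquad\omega(x)=\frac1{2\pi i}\int_{(1)}\frac{\Gamma_Q(s)}{\Gamma_Q(0)}x^{-s}\frac{ds}s.
$$
The functional equation gives $L(d)=\mathcal A(d)$ for $d\in\D$. For $j\geqs0$ we have
\begin{equation}\label{omega}
(x\partial_x)^j\omega(x)\ll(1+x)^{-A},\qquad(x\partial_x)^j(\omega(x)-1)\ll x^{1/4}.
\end{equation}
In particular \eqref{decomp} and Proposition \ref{prop4} show that
\begin{equation}\label{crude}
\sum_{d\in\D}L(d)^2\ll X(\log X)^2.
\end{equation}

Put $y=y_{J-1}$ and
$$
\mathcal E=\prod_{p\leqs y}\frac{L_p(\frac12,\Y)}{\E L_p(\frac12,\Y)},
$$
a product of positive factors. The next lemma is a standard twisted first moment; compare \cite[Proposition 2]{RS}.

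\begin{lemma}\label{first}
There are constants $c_0,\delta>0$ such that, if $\ell$ has no prime factor above $y$, then
$$
\sum_{d\in\D}\Psi(d/X)\chi_d(\ell)L(d)=c_0X\,\E[\Y(\ell)\mathcal E]+O\big(\ell^{O(1)}X^{1-\delta}\big).
$$
\end{lemma}

\begin{proof}
Replace $L(d)$ by $\mathcal A(d)$, and detect squarefree $d$ by $\sum_{a^2\mid d}\mu(a)$. Let $Z$ be a small fixed power of $X$.

In the terms with $a>Z$ write $d=kb^2$ with $k$ squarefree, so that $a\mid b$. On removing the Euler factors at the primes dividing $b$, we express $\mathcal A(kb^2)$ as a combination, with bounded coefficients, of the sums $\sum_n\lambda(n)\chi_k(n)n^{-1/2}\omega(nb'/kb^2)$ with $b'\mid b^2$. By \eqref{decomp}, Proposition \ref{prop4} and the divisor bound, these terms contribute
$$
\ll\sum_{b>Z}b^{1/2}\cdot\frac X{b^2}\log X\ll XZ^{-1/2}\log X.
$$

For $a\leqs Z$ we may assume $(a,Q\ell)=1$. Put $d=a^2m$, and apply Poisson summation to $m\equiv\bar a^2\bmod Q$ with modulus $Qn\ell$. As $Q$ is a square, the result is
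$$
\frac{2X\mu(a)}{a^2Q\sqrt\ell}\sum_{k\in\mathbb Z}\sum_{(n,a)=1}\frac{\lambda(n)}n\frac{G_k(n\ell)}{\sqrt{n\ell}}\,\epsilon_{n\ell}\,e\Big(\frac{k\overline{a^2n\ell}}Q\Big)w(n),
$$
where
$$
w(n)=\int\Psi(x)\,\omega\Big(\frac n{xX}\Big)e\Big(-\frac{kxX}{a^2Qn\ell}\Big)dx.
$$

Let $k\neq0$. The function $w$ and its derivatives with respect to $\log n$ are
$$
\ll(1+n/X)^{-A}\big(1+|k|X/(a^2n\ell)\big)^{-A}.
$$
Hence its Mellin transform on $\re z=-1/4$ is
$$
\ll(a^2\ell/X)^{1/4}(1+|z|)^{-A}\big(1+|k|/(a^2\ell)\big)^{-A}.
$$
Expand the factor $\epsilon_{n\ell}\,e(k\overline{a^2n\ell}/Q)$ in Dirichlet characters $\psi(n)$ modulo $Q$. By (G1)--(G3), the series
$$
\sum_{(n,a)=1}\frac{\lambda(n)\psi(n)}{n^s}\frac{G_k(n\ell)}{\sqrt{n\ell}}
$$
is the entire function $L(s,f\otimes\chi_{k_1}\psi)$ times an Euler product that converges absolutely for $\re s\geqs3/4$. In that half-plane the series is $\ll(a|k|\ell(1+|s|))^{O(1)}$. So the terms with $k\neq0$ contribute $\ll X^{3/4}(Z\ell)^{O(1)}$ in total.

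For $k=0$ we use
$$
\frac{G_0(n\ell)}{n\ell}\sum_{(a,Qn\ell)=1}\frac{\mu(a)}{a^2}=\E\Y(n\ell)\prod_p\Big(1-\frac1{p^2}\Big).
$$
Completing the sum over $a$ costs $O(\ell X^{1+\varepsilon}/Z)$, since $\sum_{n\ell=\square}|\lambda(n)|n^{-1/2-\varepsilon}\ll\ell$ by \eqref{lambda}. What remains is a positive constant times
$$
X\int\Psi(x)\,\frac1{2\pi i}\int_{(1)}\mathcal M_\ell(\tfrac12+s)\frac{\Gamma_Q(s)}{\Gamma_Q(0)}(xX)^s\frac{ds}s\,dx,\qquad\mathcal M_\ell(s)=\sum_n\frac{\lambda(n)\E\Y(n\ell)}{n^s}.
$$
Now $\mathcal M_\ell(s)$ is $L(2s,\sym^2f)$ times an Euler product which converges absolutely and is $O(\ell)$ for $\re s\geqs9/20$. Comparing Euler factors, we see that $\mathcal M_1(\frac12)>0$ and $\mathcal M_\ell(\frac12)=\mathcal M_1(\frac12)\E[\Y(\ell)\mathcal E]$. Moving the contour to $\re s=-1/20$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}]
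We replace $W$ by $T_{J-1}$, apply Lemma \ref{first}, and then replace $T_{J-1}(\Y)$ by $W(\Y)$. Both replacements are handled by Cauchy's inequality and Lemma \ref{poly}. In the first we use \eqref{crude} and \eqref{poisson}, and in the second the bound $\|\mathcal E\|_2\ll(\log X)^{O(1)}$. Thus
\begin{equation}\label{model}
\sum_{d\in\D}\Psi(d/X)W(d)L(d)=c_0X\,\E[W(\Y)\mathcal E]+O\big(Xe^{-V^2/6}\big).
\end{equation}

Let $\E_\kappa$ denote expectation with respect to the density
$$
\rho=\prod_{p\leqs y}\frac{e^{\kappa a_p\Y(p)}}{\E e^{\kappa a_p\Y(p)}}.
$$
The $\Y(p)$ remain independent. Up to errors $O(p^{-1.02})$ we have
\begin{align*}
\E_\kappa[a_p\Y(p)]&=\kappa a_p^2,&\log\E e^{\kappa a_p\Y(p)}&=\tfrac12\kappa^2a_p^2,\\
\E_\kappa\log L_p(\tfrac12,\Y)&=\kappa a_p^2+\tfrac12a_p^2-\tfrac1p,&\log\E L_p(\tfrac12,\Y)&=a_p^2-\tfrac1p.
\end{align*}
Under $\E_\kappa$ each $P_j(\Y)$ has mean $\kappa V+O(1)$ and variance $O(V)$, so that $\E_\kappa\log W(\Y)=O(V^{1/3})$. By Jensen's inequality,
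$$
\log\E[W(\Y)\mathcal E]\geqs\E_\kappa\big[\log W(\Y)+\log\mathcal E-\log\rho\big]=-\tfrac12(1-\kappa)^2(J-1)V+O(V^{1/3}).
$$
Inserting this in \eqref{model} proves the proposition.
\end{proof}

\section{Proof of Proposition \ref{prop3}}

Since $U_J=\log X$, for $v\geqs0$ the functions $h_i(v)$ add up to $\eta((\log X-v)/U_1)$. Therefore $F_0(d)$ is the sum \eqref{decomp} with $\tau_0=0$ and
$$
h(v)=\omega(e^v/d)-\eta\big((\log X-v)/U_1\big).
$$
By \eqref{omega}, uniformly for $d\in\D$, this function and its derivatives are bounded and decay exponentially with the distance from $v$ to $[\log X-2U_1,\log X]$. Proposition \ref{prop4} and Minkowski's inequality give $\sum_{d\in\D}F_0(d)^2\ll XU_1^2$, which is the first assertion.

Now let $1\leqs i<J$. The function $h_i$ has bounded derivatives and vanishes for $v\geqs\log X-U_i$. So \eqref{decomp}, Lemma \ref{offdiag} and Proposition \ref{prop4} give
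$$
\sum_m\Phi\Big(\frac m{2X}\Big)\chi_m(\ell)F_i(m)^2=2X\widehat\Phi(0)\,\E\big[\X(\ell)F_i(\X)^2\big]+O(\ell^2X/y_i).
$$
We use the inequalities $W_{i-1}\leqs T_{i-1}+R_{i-1}\leqs W_{i-1}+2R_{i-1}$. Since $y_{i-1}^{5r}\leqs y_i$, we obtain
\begin{equation}\label{transfer}
\sum_{d\in\D}W_{i-1}(d)F_i(d)^2\ll X\,\E\big[(W_{i-1}+R_{i-1})(\X)F_i(\X)^2\big]+X.
\end{equation}

Integration by parts shows that
\begin{equation}\label{htilde}
\tilde h_i(z)\ll_AU_{i+1}(1+U_i|z|)^{-A}\qquad(|\re z|\leqs1/\log X).
\end{equation}
We have
$$
F_i(\X)=\frac1{2\pi}\int\tilde h_i(it)\prod_{p\leqs X}L_p(\tfrac12+it,\X)\,dt,
$$
and by independence and \eqref{lambda} the product has $L^4$ norm $\ll(\log X)^{O(1)}$. Hence $\|F_i(\X)\|_4\ll(\log X)^{O(1)}$. By Lemma \ref{poly}, the term $R_{i-1}$ therefore contributes $O(X)$ to \eqref{transfer}.

For the term $W_{i-1}$ we use \eqref{tilt} with $\alpha=\kappa-2$. Put $P=P_1(\X)+\dots+P_{i-1}(\X)$. Mellin inversion gives
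$$
\E\big[e^{\alpha P}F_i(\X)^2\big]=\frac1{(2\pi i)^2}\iint D(z_1,z_2)\tilde h_i(z_1)\tilde h_i(z_2)\,dz_1dz_2
$$
on the lines $\re z_j=1/\log X$, where
$$
D(z_1,z_2)=\sum_{n_1,n_2}\frac{\lambda(n_1)\lambda(n_2)\,\E[e^{\alpha P}\X(n_1n_2)]}{n_1^{1/2+z_1}n_2^{1/2+z_2}}.
$$
With $s_j=\frac12+z_j$, the Euler factor of $D$ is $1+\sigma_p+O(p^{-1.02})$ for $p>y_{i-1}$. For $p\leqs y_{i-1}$ it is
$$
1+\sigma_p+a_p^2\big(\tfrac12\alpha^2+\alpha p^{-z_1}+\alpha p^{-z_2}\big)+O(p^{-1.02}).
$$
Comparing with \eqref{Zp}, we find that
$$
D(z_1,z_2)\ll|\mathcal Z(\tfrac12+z_1,\tfrac12+z_2)|\exp\Big(\sum_{p\leqs y_{i-1}}a_p^2\big(\tfrac12\alpha^2+\alpha\re(p^{-z_1}+p^{-z_2})\big)\Big).
$$

This is always $\ll((1+|z_1|+|z_2|)\log X)^{O(1)}$. Since $U_i/U_{i-1}=(\log X)^{1/J}$, it follows from \eqref{htilde} that the range $\max|z_j|>1/U_{i-1}$ contributes $O((\log X)^{-A})$. In the remaining range we write $p^{-z_j}=1+O(|z_j|\log p)$ and use \eqref{lambda}, obtaining
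$$
D(z_1,z_2)\ll|z_1+z_2|^{-1}\exp\big((\tfrac12\alpha^2+2\alpha)(i-1)V\big).
$$
The integral of $|z_1+z_2|^{-1}$ over this range is $O(V/U_{i-1})$, and $U_{i+1}^2/U_{i-1}=e^{(i-1)V+4V}$. Therefore
$$
\E\big[e^{\alpha P}F_i(\X)^2\big]\ll V\exp\big((\tfrac12\alpha^2+2\alpha+1)(i-1)V+4V\big).
$$
Finally $\frac12\alpha^2+2\alpha+1-\alpha\kappa=\beta$, so \eqref{tilt} gives
$$
\E\big[W_{i-1}(\X)F_i(\X)^2\big]\ll\exp\big(\beta(i-1)V+5V\big).
$$
Together with \eqref{transfer}, this proves Proposition \ref{prop3}.

\begin{thebibliography}{99}

\bibitem{AB} L.-P. Arguin and E. Bailey, \emph{Lower bounds for the large deviations of Selberg's central limit theorem}, Mathematika 71 (2025).

\bibitem{Br} F. Brumley, \emph{Effective multiplicity one on $\mathrm{GL}_N$ and narrow zero-free regions for Rankin--Selberg $L$-functions}, Amer. J. Math. 128 (2006).

\bibitem{FH} S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$}, Ann. of Math. 142 (1995).

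\bibitem{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem{GL} S. Gelbart and E. Lapid, \emph{Lower bounds for $L$-functions at the edge of the critical strip}, Amer. J. Math. 128 (2006).

\bibitem{Go} D. Goldfeld, \emph{Conjectures on elliptic curves over quadratic fields}, Lecture Notes in Math. 751, Springer, 1979.

\bibitem{HRS} W. Heap, M. Radziwi{\l\l} and K. Soundararajan, \emph{Sharp upper bounds for fractional moments of the Riemann zeta function}, Q. J. Math. 70 (2019).

\bibitem{HB} D. R. Heath-Brown, \emph{The average analytic rank of elliptic curves}, Duke Math. J. 122 (2004).

\bibitem{Ka} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).

\bibitem{KS} J. P. Keating and N. C. Snaith, \emph{Random matrix theory and $L$-functions at $s=1/2$}, Comm. Math. Phys. 214 (2000).

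\bibitem{Ki} H. Kim, \emph{Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$}, with Appendix 2 by H. Kim and P. Sarnak, J. Amer. Math. Soc. 16 (2003).

\bibitem{Ko} W. Kohnen, \emph{On the proportion of quadratic character twists of $L$-functions attached to cusp forms not vanishing at the central point}, J. Reine Angew. Math. 508 (1999).

\bibitem{KL} D. Kriz and C. Li, \emph{Goldfeld's conjecture and congruences between Heegner points}, Forum Math. Sigma 7 (2019).

\bibitem{Li} X. Li, \emph{Moments of quadratic twists of modular $L$-functions}, Invent. Math. 237 (2024).

\bibitem{On} K. Ono, \emph{Nonvanishing of quadratic twists of modular $L$-functions and applications to elliptic curves}, J. Reine Angew. Math. 533 (2001).

\bibitem{OS} K. Ono and C. Skinner, \emph{Non-vanishing of quadratic twists of modular $L$-functions}, Invent. Math. 134 (1998).

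\bibitem{OA} OpenAI, \emph{The mean analytic rank of quadratic twists of elliptic curves}, preprint (2026), github.com/openai/math.

\bibitem{PP} A. Perelli and J. Pomyka{\l}a, \emph{Averages of twisted elliptic $L$-functions}, Acta Arith. 80 (1997).

\bibitem{RS} M. Radziwi{\l\l} and K. Soundararajan, \emph{Moments and distribution of central $L$-values of quadratic twists of elliptic curves}, Invent. Math. 202 (2015).

\bibitem{So} K. Soundararajan, \emph{Nonvanishing of quadratic Dirichlet $L$-functions at $s=\frac12$}, Ann. of Math. 152 (2000).

\bibitem{SY} K. Soundararajan and M. P. Young, \emph{The second moment of quadratic twists of modular $L$-functions}, J. Eur. Math. Soc. 12 (2010).

\end{thebibliography}

\end{document}
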